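\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cG}{\mathcal G}
\newcommand{\bC}{\mathbf C}\newcommand{\bR}{\mathbf R}\newcommand{\bQ}{\mathbf Q}
\newcommand{\bZ}{\mathbf Z}\newcommand{\bH}{\mathbf H}\newcommand{\bz}{\mathbf z}
\newcommand{\ii}{\mathtt i}
\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\Hom}{Hom}
\newcommand{\Astab}{\mathcal A\mathrm{Stab}}

\begin{document}
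\title{A nilpotent orbit theorem for stability conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mirror symmetry predicts that a degenerating family of Calabi--Yau manifolds carries a family of Bridgeland stability conditions. Robotis and Vilches propose that the degenerate fiber is recorded by a limit of this family.

We prove that such a limit always exists. Consider a holomorphic family of stability conditions over a punctured disc, on any triangulated category, with an autoequivalence as monodromy and central charges of moderate growth. We show that the monodromy is quasi-unipotent on the charge lattice and that every radial path is quasi-convergent. The category is filtered by growth of mass, and the graded pieces carry stability conditions with the support property. This applies to all one-parameter degenerations of the mirror of a projective K3 surface.
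\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a Calabi--Yau manifold with mirror $X^\vee$. Each complex structure on $X^\vee$ is expected to give a stability condition on $\cD^b(X)$ whose central charge is the period map \cite{Br09}. Robotis and Vilches \cite[Heuristic 1.1]{RV} propose that degenerate complex structures should likewise give boundary points of the space $\Astab(X)$ of augmented stability conditions \cite{HR}. The relevant boundary points consist of a filtration of the category and stability conditions on its graded pieces. They arise as limits of \emph{quasi-convergent} paths \cite{HJR}, along which every object has a limiting Harder--Narasimhan (HN) filtration. The evidence in \cite{RV} consists of the cusp for elliptic curves and of explicit paths for K3 and Enriques surfaces along which finitely many objects become massless.

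The periods of a degeneration are described by Schmid's nilpotent orbit theorem \cite{Sch}. The difficulty in passing from periods to objects is that a path to the puncture may cross infinitely many walls, while the support property degenerates. The purpose of the present work is to show that holomorphicity alone controls both phenomena.

\begin{defn}\label{D:deg}
Let $\cD\neq0$ be a triangulated category with charge lattice $v\colon \mathrm K_0(\cD)\twoheadrightarrow\Lambda$. A \emph{degeneration} is a holomorphic map $z\mapsto\sigma_z=(Z_z,\cP_z)$ from the upper half-plane $\bH$ to $\Stab(\cD)$, together with an autoequivalence $\Phi$ inducing $T\in\mathrm{GL}(\Lambda)$, such that:
\begin{enumerate}
\item $Z_{z+1}=Z_z\circ T$ and $\cP_{z+1}=\Phi^{-1}\cP_z$; and
\item for some $C$, we have $\|Z_z\|\le e^{C\Im z}$ when $0\le\Re z\le1$ and $\Im z\ge1$.
\end{enumerate}
\end{defn}

Periods of algebraic families satisfy (2). Thus, wherever the predicted stability conditions exist, a one-parameter degeneration of $X^\vee$ gives a degeneration in this sense.

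\subsection{Main results}
Write $z=x+\ii y$ and $q=e^{2\pi\ii z}$.

\begin{introthm}[= Theorems \ref{T:monodromy} and \ref{T:limit}]\label{T:A}
For every degeneration, $T$ is quasi-unipotent and each path $y\mapsto\sigma_{x+\ii y}$ is quasi-convergent.
\end{introthm}

After the base change $z\mapsto nz$, we have $T=e^N$ with $N$ nilpotent. After multiplying by a power of $q$, which changes $\Phi$ by an even shift,
\begin{equation}\label{E:expansion}
Z_z=\sum_{\alpha\ge0}q^\alpha\,a_\alpha\circ e^{zN},\qquad a_\alpha\in\Hom(\Lambda,\bC),\quad a_0\ne0 .
\end{equation}
We describe the limit along $x=0$; other rays are reduced to this one by translation. Let $\cD_{\alpha,k}$ consist of the objects of mass $m_{\ii y}(E)=O(q^\alpha y^k)$, and let $\cG_{\alpha,k}$ be its quotient by the objects of mass $o(q^\alpha y^k)$. Let $\Lambda_{>\alpha}\subset\Lambda$ be the saturation of the subgroup generated by the classes of the objects of all $\cD_{\beta,j}$ with $\beta>\alpha$.

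\begin{introthm}\label{T:B}
Consider a degeneration normalized as in \eqref{E:expansion}.
\begin{enumerate}
\item Every $E\ne0$ has $m_{\ii y}(E)\sim C_E\,q^\alpha y^k$, where $(\alpha,k)$ lies in a finite subset of $\bZ_{\ge0}^2$. The $\cD_{\alpha,k}$ form a finite filtration of $\cD$ by thick subcategories.
\item The map $E\mapsto N^kv(E)\bmod\Lambda_{>\alpha,\bQ}$ descends to $\cG_{\alpha,k}$. The path induces a stability condition on $\cG_{\alpha,k}$ with central charge $\frac{\ii^k}{k!}a_\alpha\circ N^k$, satisfying the support property with respect to this map.
\item The functor $\Phi$ preserves the filtration, and $\Phi[-2\alpha]$ fixes the stability condition on $\cG_{\alpha,k}$. Moreover, $\frac1n\log m_z(\Phi^nE)\to0$ for all $E\ne0$.
\end{enumerate}
\end{introthm}

When only $k=0$ occurs, for instance when $N=0$, the lattices in (2) are the subquotients of $\Lambda$ used in \cite{HR}, and the limit is a point of $\Astab(\cD)$. For $k>0$ they are quotients of those lattices. This is unavoidable: Example~\ref{Ex:abelian} gives a degeneration on an abelian surface whose limit fails the stronger support property. So to accommodate all degenerations, the definition of $\Astab$ has to allow such quotients.

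The main step is a categorical form of Schmid's theorem.

\begin{introthm}[= Theorem \ref{T:orbit} and Corollary \ref{C:vanishing}, simplified]\label{T:C}
Let $\cK\subset\cD$ consist of the objects with $m_{\ii y}(E)\to0$. For $y\gg0$, the nilpotent orbit $a_0\circ e^{zN}$ is the central charge of a holomorphic family of stability conditions on $\cD/\cK$, whose slicings approximate the $\cP_z$ uniformly as $y\to\infty$. If $a_0\circ N=0$, then the image of $N$ lies in the span of the classes of objects of $\cK$.
\end{introthm}

For a Calabi--Yau degeneration, $a_0\circ N=0$ is Wang's criterion for finite Weil--Petersson distance \cite{Wa}. The last assertion then says that vanishing cycles are accounted for by massless objects, as expected at a conifold point \cite{St,AHK}.

We do not construct the families predicted by mirror symmetry, nor do we address convergence in the strong topology of \cite{HR}. For K3 surfaces the families are known, and we obtain:

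\begin{introthm}[= Theorem \ref{T:K3}, simplified]
Let $S$ be a complex projective K3 surface. After a finite base change, every one-parameter degeneration of its mirror, of type I, II or III, lifts to a degeneration on $\cD^b(S)$. Thus Theorems \ref{T:A}--\ref{T:C} apply to it.
\end{introthm}

\subsection{Relations to other work}
The criterion \cite[Thm.~B]{RV} concerns real paths along which $\Im Z$ is constant and $Z$ converges, and it assumes a uniform support property. Here we need a punctured disc, but the central charges may diverge and the support property is a conclusion. Limits with massless objects are also studied in \cite{Wo,BPPW}. For spaces of differentials, limits with several scales are provided by \cite{BCGGM}, and a categorical version for $A_n$ quivers is in \cite{BMS}. Large volume limits were formalized by Bayer \cite{Ba09}. Using the geometry of sheaves, Xu \cite{Xu} proves quasi-convergence of certain large volume rays on every smooth projective variety.

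Our main tool is a maximum principle in which an object is replaced by one of its factors at a wall, in the spirit of Denef's split attractor flows \cite{De}. We combine it with Brody--Zalcman rescaling and with an analogue of the Grace--Walsh--Szeg\H{o} theorem. Multi-affine central charges appear in Liu's construction on products \cite{Liu}, and their connection with roots of polynomials and monotonicity of phases in the work of Li \cite{Li}. The local argument for convexity of mass in Lemma~\ref{L:variation} is used for K3 categories in \cite{FLL}.

\subsection{Structure of the paper}
Section~\ref{S:prelim} contains preliminaries and a criterion for the existence of limit HN filtrations. Section~\ref{S:max} proves the maximum principle. Section~\ref{S:orbits} treats families whose central charge is exactly a nilpotent orbit. Section~\ref{S:estimates} gives estimates for general degenerations, from which Theorems \ref{T:A}--\ref{T:C} are deduced in Section~\ref{S:main}. Section~\ref{S:K3} concerns K3 and abelian surfaces.

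\subsection*{Notation and conventions}
Stability conditions satisfy the support property. We write $m(E)$ for the mass and $\phi^\pm(E)$ for the extreme HN phases. The \emph{stable factors} of $E$ are the Jordan--H\"older factors of its HN factors. The distance between two slicings is the supremum over $E\ne0$ of the differences of the $\phi^\pm(E)$. A bar denotes the image in a quotient category or lattice. The constant $C>0$ may change from line to line.

\section{Preliminaries}\label{S:prelim}

\subsection{Families of stability conditions}
We use three standard facts.
\begin{enumerate}
\item[(S1)] Suppose a quadratic form $Q$ is non-negative on $\sigma$-semistable classes and negative definite on $\ker Z$. Then a neighborhood of $\sigma$ covers the component of $Z$ in the set of central charges with $Q$-negative definite kernel \cite[Thm.~1.2]{Ba19}.
\item[(S2)] The functions $\phi^\pm(E)$ and $\log m(E)$ are continuous in $\sigma$, uniformly in $E$ \cite[Prop.~8.1]{Br07}. Hence on a compact set $\|v(E)\|\le Cm(E)$, and masses of non-zero objects are bounded away from zero.
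\item[(S3)] Two stability conditions with equal central charges and slicings at distance less than $1$ coincide \cite[Lem.~6.4]{Br07}.
\end{enumerate}
A \emph{family} is a continuous map $t\mapsto\sigma_t$ to $\Stab(\cD)$. Since $\sigma\mapsto Z$ is a local homeomorphism, lifts of central charges over a connected manifold are determined by one value. When they exist, they depend continuously on parameters if that value does. We call $(t,v)$ a \emph{(semi)stable pair} if $v$ is the class of a $\sigma_t$-(semi)stable object.

\begin{lem}\label{L:local}
Fix $\sigma$, $R>0$ and $E$. For $\tau$ near $\sigma$, every $\tau$-semistable object of mass at most $R$ is $\sigma$-semistable. Moreover, the $\tau$-HN filtration of $E$ refines the $\sigma$-HN filtration, and the $\tau$-stable factors of the $\sigma$-HN factor of phase $\phi$ lie in $\cP_\sigma(\phi)$. In particular, stability of $E$ is open.
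\end{lem}
\begin{proof}
The $\sigma$-semistable objects of bounded mass have finitely many classes, so their phases form a $\delta$-separated set for some $\delta>0$. By (S2), for $\tau$ near $\sigma$ the objects in question have bounded $\sigma$-mass, and their $\sigma$-phases lie in an interval of length less than $\delta$. In the second assertion this interval contains $\phi$.
\end{proof}

\begin{lem}\label{L:variation}
Let $\sigma_t$ be a path with $Z_t$ of class $C^1$, and fix $E\ne0$.
\begin{enumerate}
\item Let $f$ be continuous. If $\Re(\dot Z_t/Z_t)\le f(t)$ on all $\sigma_t$-stable factors of $E$, then $\log m_t(E)-\int f$ is non-increasing. The same holds with $\Im$ and $\pi\phi_t^\pm(E)$ in place of $\Re$ and $\log m_t(E)$, and with the inequalities reversed.
\item Suppose $Z_t$ is affine in $t$ and $\psi\colon\bR\to\bR_{\ge0}$ is convex. Then $m^\psi_t(E):=\sum_F m_t(F)\psi(\phi_t(F))$, summed over the HN factors, is convex in $t$.
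\end{enumerate}
\end{lem}
\begin{proof}
For $t$ near $t_0$, the $\sigma_t$-stable factors of $E$ have finitely many classes, and they filter its $\sigma_{t_0}$-HN factors $E_j$ as in Lemma~\ref{L:local}. Expanding their $\log Z_t$ to first order bounds the Dini derivatives at $t_0$, which proves (1).

The function $\hat\psi(re^{\ii\pi\phi})=r\psi(\phi)$ is homogeneous, and it is convex on narrow sectors since $\psi''+\pi^2\psi\ge0$. So $m_t^\psi(E)\ge\sum_j\hat\psi(Z_t(E_j))$ near $t_0$, with equality at $t_0$. A continuous function that is touched from below by a convex function at every point is convex.
\end{proof}

\begin{lem}\label{L:constant}
Let $\sigma_t$ be a family over a connected space and $\Lambda'\subset\Lambda$ a subgroup. Suppose that whenever a semistable object has class in $\Lambda'$, so do its stable factors. Then the category of objects whose $\sigma_t$-HN factors have classes in $\Lambda'$ is independent of $t$.
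\end{lem}
\begin{proof}
For $s$ near $t$, the class of each $\sigma_t$-HN factor of $E$ is a sum of classes of $\sigma_s$-stable factors. Each of the latter is a sum of classes of $\sigma_t$-stable factors. So membership is locally constant.
\end{proof}

\subsection{Limit slicings}
For $t$ in an orthant $[t_0,\infty)^d$, we write $t\to\infty$ to mean $\min t_j\to\infty$. A family over the orthant \emph{has a limit slicing} if each $E$ has a finite filtration with factors $G_1,\dots,G_n$ such that $\phi_t^\pm(G_j)\to\phi_j$, where $\phi_1>\dots>\phi_n$. The objects with $\phi^\pm_t\to\phi$ then form a slicing $\cP_\infty$, and $\phi_t^\pm(E)\to\phi_\infty^\pm(E)$.

For this it suffices that the HN phases of each $E$ lie within $o(1)$ of a $\delta$-separated set, depending on $E$. Indeed, on a smaller orthant the truncations of $E$ between the points of that set are locally constant by (S2), hence constant.

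\begin{thm}[Special case of {\cite[\S2]{HJR}}]\label{T:HJR}
Let $\sigma_y$ be a path with a limit slicing. Suppose that each $Z_y(v)$ vanishes identically or is asymptotic to $ce^{-2\pi\alpha y}y^k$ for some $c\ne0$, $\alpha$ and $k$. Then the path is quasi-convergent. For $\rho=e^{-2\pi\alpha y}y^k$, the objects of mass $O(\rho)$ and of mass $o(\rho)$ form thick subcategories. Their quotient has a pre-stability condition with central charge $\lim Z_y/\rho$, whose semistable objects of phase $\phi$ are the images of objects of $\cP_\infty(\phi)$.
\end{thm}

The mass in the quotient is $\lim m_y/\rho$. We will produce limit slicings by the following criterion.

\begin{prop}\label{P:devissage}
Let $\sigma_t$ be a family over an orthant, $\cK\subset\cD$ a thick subcategory and $\cQ$ a slicing of $\cD/\cK$. Suppose that:
\begin{enumerate}
\item the HN phases of each object of $\cK$ lie within $o(1)$ of a finite set; and
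\item each $E\notin\cK$ sits in triangles $L'\to E\to E'$ and $E''\to E\to L''$ with $L',L''\in\cK$ and
\[
\limsup\phi_t^+(E')\le\phi^+_\cQ(\bar E),\qquad\liminf\phi_t^-(E'')\ge\phi_\cQ^-(\bar E).
\]
\end{enumerate}
Then the family has a limit slicing.
\end{prop}
\begin{proof}
Let $(b,a)$ be a component of the complement in $\bR$ of the $\cQ$-phases of $\bar E$. Lift the truncation triangle of $\bar E$ in this interval to a triangle $F\to E\to G$. Choose $F''\to F$ and $G\to G'$ as in (2), taking $F''=0$ if $F\in\cK$ and $G'=0$ if $G\in\cK$. By the octahedral axiom, $E$ has a filtration with factors $F''$, $L$, $G'$, where $L\in\cK$. The phases of $F''$ are at least $a-o(1)$, and those of $G'$ are at most $b+o(1)$. In between, the HN factors of $E$ are those of $L$. There are finitely many intervals, so by (1) the phases of $E$ lie within $o(1)$ of a finite set.
\end{proof}

\section{A maximum principle for stable objects}\label{S:max}

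\subsection{Extremal objects}
Let $F(t,v)\in[-\infty,\infty)$ be defined when $Z_t(v)\ne0$ and continuous in $t$. We call $F$ \emph{subordinate} if its value on a semistable object is at most its maximum on the stable factors.

For semistable $E$ with stable factors $E_j$, the vector $v(E)/Z(E)$ is the average of the $v(E_j)/Z(E_j)$ with weights $m(E_j)/m(E)$. So convex functions of $v/Z_t(v)$ satisfy Jensen's inequality for these weights. Since $m(E_j)\le m(E)$, so does $\|L_tv\|^2/|Z_t(v)|^{2p}$ for $L_t$ linear and $p\ge1$. Sums of such functions are subordinate. They remain so after composing with an increasing function or adding a function of $t$.

\begin{lem}\label{L:max}
Let $\sigma_t$ be a family over a compact metric space. Let $F$ be subordinate, with finite supremum over the semistable pairs. For $\epsilon>0$, the function $F_\epsilon=F-\epsilon\log|Z_t(v)|$ attains its maximum over the semistable pairs. If $(t,v)$ is a maximizer, then $t$ is a local maximum of $F_\epsilon(\,\cdot\,,v)$. As $\epsilon\to0$, the value of $F$ at a maximizer tends to $\sup F$.
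\end{lem}
\begin{proof}
A maximizing sequence $(t_n,v(E_n))$ has bounded mass. We may therefore assume that the class is constant and $t_n\to t$. By Lemma~\ref{L:local}, $E_n$ is $\sigma_t$-semistable for large $n$, so the maximum is attained. A maximizing object is stable, since otherwise one of its factors has no smaller value of $F$ and strictly smaller mass. It stays stable near $t$, so $t$ is a local maximum. The last assertion holds because masses are bounded away from zero.
\end{proof}

\begin{lem}\label{L:stationary}
Let $\sigma_z$ be holomorphic near the disc $|z-z_0|\le R$. Let $\xi(z,v)$ be vector-valued and locally holomorphic in $z$, with $\|\xi\|^2$ subordinate and at most $B>0$ on semistable pairs. For every semistable pair $(z_0,v_0)$ and $\eta>0$, some semistable pair over the disc satisfies
\[
\|\xi\|^2\ge\|\xi(z_0,v_0)\|^2-\eta,\qquad\|\partial_z\xi\|^2\le2B/R^2 .
\]
\end{lem}
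\begin{proof}
Apply Lemma~\ref{L:max} to $F=\|\xi\|^2-2B|z-z_0|^2/R^2$. For small $\epsilon$ a maximizer lies in the interior and satisfies the first inequality. There, $0\ge\partial\bar\partial F_\epsilon=\|\partial_z\xi\|^2-2B/R^2$.
\end{proof}

\subsection{Pencils and polarization}
A \emph{pencil} is a family over an open disc or half-plane with central charges $Z_w=B+wA$. A M\"obius change of coordinate takes pencils to pencils, once the denominator is cleared using the $\bC$-action.

\begin{lem}\label{L:pencil}
Let $\Delta$ be an open disc or half-plane, and let $\sigma$ have central charge $B+w_0A$ with $w_0\in\Delta$. Then $\sigma$ extends to a pencil $B+wA$ over $\Delta$ if and only if $B(v)+wA(v)\ne0$ for all $w\in\Delta$ and all $\sigma$-semistable classes $v$.
\end{lem}
\begin{proof}
We may take $\Delta$ to be the unit disc and $w_0=0$. The condition becomes $|A|\le|B|$ on $\sigma$-semistable classes. Fix $r<1$. If the condition holds, (S1) applied to $|B|^2-r^2|A|^2-\delta\|\cdot\|^2$ with $\delta$ small gives a lift over $|w|\le r$.

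Conversely, suppose $A\neq0$ and apply Lemma~\ref{L:max} on $|w|\le r$ to $F=\log\big((r-|w|)\,|A(v)/Z_w(v)|\big)$. At a maximizer write $Z_w(v)=A(v)(w-\rho)$. Moving $w$ toward $\rho$ does not increase $F_\epsilon$, so $r-|w|\le|w-\rho|$, that is, $F\le0$. Hence $\sup F\le0$. Now put $w=0$ and let $r\to1$.
\end{proof}

\begin{cor}\label{C:pencil}
For a pencil over $\bH$ and a semistable pair $(w,v)$, the ratio $A(v)/Z_w(v)$ is $0$ or $1/(w-\rho)$ with $\Im\rho\le0$. Consequently:
\begin{enumerate}
\item $\log m_w(E)$ and $\pi\phi_w^\pm(E)$ are $1$-Lipschitz for the metric $|dw|/\Im w$;
\item $\phi_w^\pm(E)$ is non-increasing in $\Re w$; and
\item any two of the slicings are at distance at most $1$.
\end{enumerate}
\end{cor}
\begin{proof}
The first statement is Lemma~\ref{L:pencil}, and (1) and (2) follow by Lemma~\ref{L:variation}. Any ordered pair of distinct points of $\bH$ is the image of a pair $(\zeta,\zeta+s)$ with $s>0$ under an element of $\mathrm{SL}_2(\bR)$. The argument of its denominator varies by less than $\pi$ on $\bH$, so (3) follows from (2).
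\end{proof}

The \emph{polarization} of a polynomial of degree at most $d$ is the symmetric function of $\bz=(z_1,\dots,z_d)$ that is affine in each variable and restricts to the polynomial on the diagonal.

\begin{lem}\label{L:polar}
A family over $\bH$ whose central charge is a polynomial of degree at most $d$ extends uniquely from the diagonal to a family over $\bH^d$ with the polarized central charge. The extension is symmetric.
\end{lem}
\begin{proof}
By a M\"obius transformation we replace $\bH$ by the unit disc. Fix $r<1$. Suppose the lift exists over the closed polydisc of radius $\rho\le r$, as it does for small $\rho>0$. It suffices to bound $\|v\|/|Z_\bz(v)|$ on its semistable pairs independently of $\rho$, since (S1) then increases $\rho$ by a definite amount.

Put $P_\bz=\prod_j(X-z_j)$ and fix a Hermitian norm on polynomials. By Lemma~\ref{L:max}, the function
\[
\log\|v\|+(1+\epsilon)\log\big(\|P_\bz\|/|Z_\bz(v)|\big)
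\]
has a maximizer $(\bz,v)$, and $\bz$ is a local maximum for this $v$. Write $Z_\bz(v)=\lambda(P_\bz)$ with $\lambda$ linear. The norm is strictly convex on the affine hyperplane $\lambda=1$. So $P_\bz/\lambda(P_\bz)$ is not interior to a segment of polynomials with all $d$ roots in the closed disc of radius $\rho$.

Such a segment exists if some $|z_j|<\rho$, by varying $z_j$. It also exists if two distinct roots $z_1,z_2$ lie on the circle. Indeed, the quadratics $aX^2+bX+\bar a\rho^2$ with $b\in\bR$ form a real vector space of dimension three. It contains a multiple of $(X-z_1)(X-z_2)$, and having two distinct roots on the circle is an open condition in it. Multiply this space by $\prod_{j>2}(X-z_j)$. The level sets of $\lambda$ on the result contain real lines, giving the segment.

So every maximizer lies on the diagonal, where the given family provides a bound depending only on $r$. Let $\epsilon\to0$. Symmetry follows from uniqueness of lifts.
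\end{proof}

\section{Limits of nilpotent orbits}\label{S:orbits}

\subsection{The end of a pencil}

\begin{prop}\label{P:end}
Let $Z_w=B+wA$ be a pencil over $\bH$. Suppose that $A$ factors through a normed quotient lattice $\bar\Lambda$, and that there are $C_0$ and $y_0$ with
\begin{equation}\label{E:endhyp}
y\,\|\bar v(E)\|\le C_0\,m_{\ii y}(E)\qquad\text{for all $E$ and all $y\ge y_0$.}
\end{equation}
Let $\cK$ consist of the objects whose HN factors have $\bar v=0$.
\begin{enumerate}
\item The category $\cK$ is thick, closed under taking stable factors and independent of $w$. The pencil is constant on $\cK$.
\item The path $\sigma_{\ii y}$ has a limit slicing. It induces a stability condition on $\cD/\cK$ with central charge $\ii A$ and mass $\bar m=\lim m_{\ii y}/y$, and $\|\bar v\|\le C_0\bar m$.
\item Fix $E$ and let $w\to\infty$ with $\Im w\ge|w|/2$. The stable factors of $E$ in $\cK$ have bounded total mass. Each other stable factor has phase $\phi+\frac1\pi\arg w-\frac12+o(1)$, with $\phi$ an HN phase of $\bar E$.
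\end{enumerate}
\end{prop}
\begin{proof}
By Corollary~\ref{C:pencil}, $\Im(A/Z_w)\le0$ on stable objects, with equality only if $A=0$. So Lemma~\ref{L:constant} applies to $\ker A$. By Lemma~\ref{L:variation}, objects whose HN factors lie in $\ker A$ have constant phases and mass. By \eqref{E:endhyp} they are exactly the objects of $\cK$. This proves (1) except for thickness.

Put $t=-1/w$ and divide by $w$. This gives a pencil $A-tB$ over $\bH$ with mass $\hat m_t=m_w/|w|$. For a stable factor $F$ of $E$, Corollary~\ref{C:pencil} shows that the derivative of $|A(F)-tB(F)|$ in the direction $\ii$ is at least $\Im t\,|B(F)|^2/\hat m_t(F)$. As mass is convex,
\[
\hat m_t(E)+\Im t\sum_F\frac{|B(F)|^2}{\hat m_t(F)}\le\hat m_{t+\ii}(E)\le C_E\qquad(|t|\le1).
\]
Assume $\Im t\ge|t|/2$. For $F\in\cK$ we have $\hat m_t(F)=|tB(F)|$, so these factors have $\sum m_w(F)\le2C_E$. They have finitely many classes, by the support property at $w=\ii$. For the other factors, \eqref{E:endhyp} and Corollary~\ref{C:pencil}(1) bound $\bar v(F)$. So $A(F)$ lies in a finite subset of $\bC^*$, while $|tB(F)|^2\le2C_E^2|t|$. Thus their masses $\hat m_t$ are bounded away from zero, and their phases for $A-tB$ lie within $o(1)$ of a set $S$ that is finite modulo $2$.

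It follows that $\sigma_{\ii y}$ has a limit slicing and that $\cK$ consists of the objects of mass $o(y)$. Theorem~\ref{T:HJR} and \eqref{E:endhyp} give thickness and (2).

For $\phi\in S$, integrate a narrow bump function at $\phi$ against the distribution of $\hat m_t(E)$ over the phases. The result is continuous in $t$. For small $t$ in the sector it is either $O(|t|)$ or bounded away from zero. By connectedness the alternative is the same as on the imaginary axis, which proves (3).
\end{proof}

\subsection{Polynomial central charges}

\begin{thm}\label{T:poly}
Let $N$ be an endomorphism of $\Lambda_\bQ$ with $N^{d+1}=0$. Let $\sigma_z$ be a family over $\bH$ with $Z_z=a\circ e^{zN}$, and suppose that $\|e^{zN}v(E)\|\le C_0m_z(E)$ for all $z$ and $E$. Then its extension to $\bH^d$ has a limit slicing as $\bz=(\ii y_1,\dots,\ii y_d)\to\infty$. In particular, so does the path $\sigma_{\ii y}$.
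\end{thm}
\begin{proof}
We argue by induction on $d$, the case $d=0$ being trivial.

\emph{Step 1: the support property on $\bH^d$.} The polarization of $e^{zN}$ is
\[
X_d(\bz)=\sum_{k=0}^d\binom dk^{-1}e_k(\bz)\frac{N^k}{k!},
\]
where the $e_k$ are the elementary symmetric functions. Let $b$ be a linear form on $\Lambda_\bC$ of norm at most $1/C_0$. By Lemma~\ref{L:pencil}, $(a+tb)\circ e^{zN}$ lifts for $z\in\bH$ and $|t|<1$. By Lemma~\ref{L:polar}, so does $(a+tb)\circ X_d(\bz)$. Applying Lemma~\ref{L:pencil} in the variable $t$, for every $b$, gives $\|X_d(\bz)v(E)\|\le C_0m_\bz(E)$.

Write $\bz=(z_1,\bz')$. Then $\partial_{z_1}X_d=\frac1dNX_{d-1}(\bz')$. Comparing $z_1=\ii y$ with $z_1=2\ii y$ and using Corollary~\ref{C:pencil}(1), we get
\begin{equation}\label{E:polysupport}
y\,\|NX_{d-1}(\bz')v(E)\|\le3dC_0\,m_{(\ii y,\bz')}(E).
\end{equation}

\emph{Step 2: the quotient.} By \eqref{E:polysupport}, Proposition~\ref{P:end} applies to each pencil in $z_1$, with $\bar\Lambda=\Lambda/(\Lambda\cap\ker N)$. By Lemmas~\ref{L:constant} and \ref{L:variation}, the category $\cK$ is independent of $\bz$ and the family is constant on it. We obtain stability conditions $\sigma'_{\bz'}$ on $\cD/\cK$ with central charges $\frac\ii d\,a\circ NX_{d-1}(\bz')$. They vary continuously, since Corollary~\ref{C:pencil}(1) in the variables $\bz'$ is uniform in $z_1$. By \eqref{E:polysupport}, their restriction to the diagonal satisfies the hypotheses for $d-1$, with the norm $\|N(\cdot)\|$. By induction, $\sigma'$ has a limit slicing $\cQ$.

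\emph{Step 3: factors outside $\cK$.} Fix $E\notin\cK$ and put $\beta=\phi^+_\cQ(\bar E)$. We claim that its stable factors outside $\cK$ have phase at most $\beta+o(1)$ as $(\ii y_1,\dots,\ii y_d)\to\infty$.

Given $\delta>0$, choose $Y$ so that the $\sigma'$-phases of $\bar E$ are less than $\beta+\delta$ when $y_2,\dots,y_d\ge Y$. Put $\psi(\phi)=\max(\phi-\beta-\delta,0)$. For such $y_2,\dots,y_d$, the function $m^\psi(E)$ is bounded as $y_1\to\infty$ by Proposition~\ref{P:end}(2) and (3). It is convex in $y_1$, hence non-increasing. By symmetry it is non-increasing in every variable on $[Y,\infty)^d$, so it is bounded there.

On the other hand, suppose $Nv\ne0$, and let $k$ be maximal with $N^kv\ne0$. Then $N^kX_{d-1}(\bz')v=N^kv$ is a non-zero vector of a fixed lattice. By \eqref{E:polysupport}, the masses of stable objects outside $\cK$ therefore tend to infinity uniformly. Such a factor of $E$ must eventually have phase less than $\beta+2\delta$. This proves the claim.

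\emph{Step 4: conclusion.} Choose $\bz'$ such that the $\sigma'_{\bz'}$-phases of $\bar E$ are less than $\beta+\frac18$. Put $\bz_0=(Re^{\ii\pi/4},\bz')$ with $R$ large. By Proposition~\ref{P:end}(3), the $\sigma_{\bz_0}$-stable factors of $E$ of phase greater than $\beta$ lie in $\cK$. Truncation gives $L'\to E\to E'$ with $L'\in\cK$ and $\phi^+_{\bz_0}(E')\le\beta$. Since the family is constant on $\cK$, no semistable object of $\cK$ of phase greater than $\beta$ has a non-zero map to $E'$. A stable subobject of the first HN factor of $E'$ thus lies outside $\cK$ or has phase at most $\beta$. Step 3 gives $\limsup\phi^+(E')\le\beta$.

The dual argument, using $Re^{3\ii\pi/4}$, produces $E''$. Proposition~\ref{P:devissage} concludes the proof.
\end{proof}

\begin{cor}\label{C:poly}
In Theorem~\ref{T:poly}, any two slicings $\cP_z$ are at distance at most $d$, the functions $\log m_z(E)$ and $\pi\phi^\pm_z(E)$ are $d$-Lipschitz for $|dz|/y$, and $y^k\|N^ke^{\ii yN}v(E)\|\le Cm_{\ii y}(E)$ for all $k$.
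\end{cor}
\begin{proof}
Apply Corollary~\ref{C:pencil} to one variable at a time. The last assertion then follows from Cauchy's estimate for $e^{zN}v(E)$ on $|z-\ii y|\le y/2$.
\end{proof}

\section{Estimates near the puncture}\label{S:estimates}

Fix a degeneration and a complex matrix $M$ with $T=e^M$. By Definition~\ref{D:deg}, $Z_z=a(q)\circ e^{zM}$ with $a$ meromorphic at $0$. Multiplying by a power of $q$, we assume that $a=\sum_{\alpha\ge0}q^\alpha a_\alpha$ with $a_0\ne0$. For a pair $(z,v)$ put
\[
u=e^{zM}v,\qquad g_k=\frac{\partial_z^kZ_z(v)}{Z_z(v)},\qquad g=g_1,\qquad\text{so that}\quad\partial_zg_k=g_{k+1}-g\,g_k .
\]
The set of vectors $u$ coming from semistable pairs over $z$ is invariant under $z\mapsto z+1$. So Lemma~\ref{L:max} applies to functions of $(q,u)$ on closed horizontal strips. All pairs in this section have $y\ge1$.

\subsection{Logarithmic derivatives}

\begin{prop}\label{P:schwarz}
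Each $g_k$ is bounded on semistable pairs.
\end{prop}
\begin{proof}
The ring $\bC\{q\}$ is Noetherian. So for some $n\ge2$, every $\partial_z^kZ$ is a combination of $Z,\dots,\partial_z^{n-1}Z$ with coefficients holomorphic at $q=0$. It therefore suffices to bound, for large $y$, the locally bounded function
\[
\lambda(z)=\sup\{|g_k(z,v)|^{1/k}:1\le k<n,\ (z,v)\text{ semistable}\}.
\]
Suppose $\lambda(z_0)\ge4R$ with $R$ large. If some $z$ with $|z-z_0|\le R/\lambda(z_0)$ has $\lambda(z)>2\lambda(z_0)$, replace $z_0$ by $z$ and repeat. The total displacement is at most $\frac12$, so the process stops. We may thus assume that $\lambda\le2\lambda_0$ on the disc of radius $R/\lambda_0$ about $z_0$, where $\lambda_0=\lambda(z_0)$.

Put $\xi_k=g_k/\lambda_0^k$ and apply Lemma~\ref{L:stationary} to $\xi=(\xi_1,\dots,\xi_{n-1})$ on this disc. We find a pair with $\|\xi\|^2\ge\frac12$ and $\xi_{k+1}-\xi_1\xi_k=O(1/R)$ for $1\le k<n$. Hence $\xi_k=\xi_1^k+O(1/R)$ for $k\le n$. The differential equation gives $\xi_n=O(1/\lambda_0)=O(1/R)$. So $\|\xi\|=O(R^{-1/n})$, a contradiction for large $R$.
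\end{proof}

By Lemma~\ref{L:variation} and periodicity, semistable pairs satisfy
\begin{equation}\label{E:crude}
|Z_z(v)|\ge e^{-Cy},\qquad\|u\|\le e^{Cy}|Z_z(v)|.
\end{equation}
Choose $r\ge1$ with $2\pi r>C$, and let $Z^{\le r}$ be the sum of the terms of $Z$ with $\alpha\le r$. On semistable pairs, $Z-Z^{\le r}$ and each of its derivatives are $o(|Z|)$, uniformly as $y\to\infty$. Also $\chi(\partial_z)Z^{\le r}=0$, where
\[
\chi(X)=\prod_{\alpha=0}^r\det(X-2\pi\ii\alpha-M).
\]
Put $\ell=\deg\chi$ and $J=(g_1,\dots,g_{\ell-1})$. For a root $\mu$ of $\chi$, put $J_\mu=(\mu,\dots,\mu^{\ell-1})$.

\begin{lem}\label{L:simplex}
Consider a sequence of semistable pairs with $y\to\infty$ along which $J$ converges.
\begin{enumerate}
\item If $\partial_zJ\to0$, the limit is one of the $J_\mu$.
\item In general, there are weights $t_\mu\ge0$ with sum $1$ such that $P(\partial_z)Z/Z\to\sum_\mu t_\mu P(\mu)$ for every polynomial $P$.
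\end{enumerate}
\end{lem}
\begin{proof}
In (1), the limits satisfy $g_k=g^k$ for $k\le\ell$, so $\chi(g)=0$. For (2), reduce $P$ modulo $\chi$. It remains to show that the limit $J_*$ lies in the convex hull of the $J_\mu$. If not, there is a point $W$ with $\|J_*-W\|>\max_\mu\|J_\mu-W\|$. Apply Lemma~\ref{L:stationary} to $J-W$ on discs of radius $y/2$. This gives a sequence with $\partial_zJ\to0$ and $\liminf\|J-W\|\ge\|J_*-W\|$, contradicting (1).
\end{proof}

\subsection{Growth exponents}
Let $U\ne0$ be an $M$-stable subspace of $\Hom(\Lambda,\bC)$, and let $|\cdot|_U$ be a Hermitian norm on $\Lambda_\bC/U^\perp$. For $p\ge1$ put
\[
f_p(y)=\sup\{\log|u|_U-p\log|Z_z(v)|:(z,v)\text{ semistable},\ \Im z=y\}.
\]

\begin{lem}\label{L:exponent}
The function $f_p$ is convex, and $s_p=\lim f_p(y)/2\pi y$ is finite. There are an eigenvalue $\lambda$ of $M$ on $U$ and a root $\mu$ of $\chi$ with $\lambda+2\pi\ii s_p=p\mu$.
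\end{lem}
\begin{proof}
If $f_p$ is not convex, there are a quadratic $\psi(y)$ with $\psi''>0$ and an interval in which $f_p+\psi$ exceeds both of its endpoint values. Lemma~\ref{L:max} then gives an interior local maximum of $\log|u|_U-(p+\epsilon)\log|Z_z(v)|+\psi(y)$. This is impossible, since the function is strictly subharmonic. Finiteness of $s_p$ follows from \eqref{E:crude}.

The slope of $f_p(y)-2\pi s_py$ tends to zero. So there are $y_n\to\infty$ and $R_n\to\infty$, with $R_n\le y_n/2$, such that this function varies by at most $1$ on $[y_n-R_n,y_n+R_n]$. Put
\[
\zeta=\kappa_n\,e^{2\pi\ii s_pz}\,Z_z(v)^{-p}\,u\in\Lambda_\bC/U^\perp ,
\]
using any local branch of the power. Choose $\kappa_n>0$ so that $\sup|\zeta|_U=1$ over the semistable pairs with $y=y_n$. Choose $\eta>0$ with $\|\eta J\|^2\le\frac14$ on all semistable pairs. Lemma~\ref{L:stationary}, applied to $(\zeta,\eta J)$ on discs of radius $R_n$, gives pairs with
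\[
|\zeta|_U^2\ge\tfrac12,\qquad\partial_zJ\to0,\qquad\partial_z\zeta=(M+2\pi\ii s_p-pg)\zeta\to0 .
\]
By Lemma~\ref{L:simplex}(1), $g$ tends to a root $\mu$ along a subsequence. So $M+2\pi\ii s_p-p\mu$ is singular on $\Lambda_\bC/U^\perp$.
\end{proof}

\begin{thm}\label{T:monodromy}
The operator $T$ is quasi-unipotent.
\end{thm}
\begin{proof}
Let $U$ be an eigenline of $M$ with eigenvalue $\lambda$. For every $p\ge1$ there is a root $\mu$ with $\Re\lambda=p\,\Re\mu$. There are finitely many roots, so $\Re\lambda=0$. Thus all eigenvalues of the integer matrix $T$ have modulus one. By Kronecker's theorem they are roots of unity.
\end{proof}

\subsection{Massless classes}
After base change we may take $M=N$ to be rational and nilpotent, and we do so from now on. The roots of $\chi$ are $2\pi\ii\alpha$ with $0\le\alpha\le r$. Put
\[
Z^0_z=a_0\circ e^{zN},\qquad h=Z^0_z(v)/Z_z(v).
\]
By the Chinese remainder theorem, $Z^0=P_0(\partial_z)Z^{\le r}$ for a polynomial $P_0$ equal to $1$ at $0$ and to $0$ at the other roots. So the ratios $a_0(N^ku)/Z_z(v)$ are bounded on semistable pairs. Along a sequence as in Lemma~\ref{L:simplex}, indexing the weights by $\alpha$,
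\begin{equation}\label{E:limits}
h\to t_0,\qquad g\to2\pi\ii\sum_\alpha\alpha\,t_\alpha,\qquad\frac{a_0(N^ku)}{Z_z(v)}\to0\quad(k\ge1).
\end{equation}

\begin{prop}\label{P:lattice}
There is a saturated $T$-invariant sublattice $\Lambda'\subset\ker a_0$ such that all semistable pairs satisfy $\|\bar u\|\le C|Z_z(v)|$ in $(\Lambda/\Lambda')_\bC$. For every $Y$, the space $\Lambda'_\bQ$ is spanned by classes of semistable pairs with $y\ge Y$.
\end{prop}
\begin{proof}
Fix $U$. The function $p\mapsto f_p(y)$ is a finite supremum of affine functions on $[1,\infty)$, so it is convex and continuous. Hence $s_p$ is convex in $p$. It is also lower semicontinuous, being $\sup_y(f_p(y+1)-f_p(y))/2\pi$. So it is continuous. Lemma~\ref{L:exponent} gives $s_p/p\in\bZ_{\ge0}$, and therefore $s_p=p\,s_1$.

By convexity, $s_1=0$ if and only if $f_1$ is bounded above. So there is a largest $N$-stable subspace $U_0$ with $s_1=0$, and it contains $a_0$. For $U_0$ every $f_p$ is non-increasing. If $c>0$ bounds masses from below on the line $y=1$, it follows that semistable pairs satisfy
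\[
|u|_{U_0}\le C\,|Z_z(v)|\,\big(|Z_z(v)|/c\big)^{p-1},
\]
with $C$ independent of $p$. Letting $p\to\infty$, we see that
\begin{equation}\label{E:gap}
|Z_z(v)|<c\quad\text{implies}\quad v\in U_0^\perp .
\end{equation}

Let $V$ be the span of the classes $v\in U_0^\perp$ of semistable pairs with $y\ge Y$. It is rational and $T$-invariant. Let $U\supset U_0$ be its annihilator. If $s_1>0$ for $U$, then $f_2-f_1\to\infty$. So for large $y$ there are semistable pairs with $v\notin V$ and $|Z_z(v)|<c$, contradicting \eqref{E:gap}. Thus $U=U_0$, and we take $\Lambda'=\Lambda\cap V$.
\end{proof}

The next estimate has no additive error term. It aligns $Z^0$ with $Z$ however small $Z^0/Z$ may be.

\begin{prop}\label{P:cone}
For every $\epsilon\in(0,1)$ there are $Y$ and $C$ such that all semistable pairs with $y\ge Y$ satisfy
\[
|h|\le2,\qquad|\Im h|\le\epsilon\,\Re h,\qquad\|\bar u\|\le C|Z^0_z(v)|.
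\]
\end{prop}
\begin{proof}
The first bound follows from \eqref{E:limits}. Put $\omega=\bar u/Z_z(v)$, so that $h=a_0(\omega)$ and $\partial_z\omega=(N-g)\omega$. Let $\delta=\epsilon/12$, and define a Hermitian norm on $(\Lambda/\Lambda')_\bC$ by
\[
\|\omega\|_*^2=\sum_{k\ge1}\delta^{-2k}|a_0N^k\omega|^2+\kappa\sum_{k\ge0}\delta^{-2k}\|N^k\omega\|^2 .
\]
Then $\|N\omega\|_*$ and $|a_0N\omega|$ are at most $\delta\|\omega\|_*$. Consider the convex function
\[
\nu(\omega)=\|\omega\|_*+\epsilon^{-1}|\Im h|-\Re h .
\]
By Proposition~\ref{P:lattice} and \eqref{E:limits}, we can choose $\kappa>0$ and $Y$ so that semistable pairs with $y\ge Y$ have $\|\omega\|_*\le\frac14$ and $|\Re g|\le\delta$. Along a sequence with $\nu>0$ we then have $t_0\le\frac14$. So, enlarging $Y$, we may assume that $\nu>0$ implies $\Im g\ge3$. It suffices to prove that $\nu\le0$ for $y\ge Y$.

Suppose $\nu>0$ at such a pair. When $z$ moves with velocity $\ii\pm1$, the vector $\omega$ moves with velocity
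\[
(\Im g)(1\mp\ii)\,\omega+(\ii\pm1)(N-\Re g)\,\omega .
\]
Rotating $\omega$ preserves $\|\omega\|_*$. So for one choice of sign, the one-sided derivative of $\nu$ in the direction $(1\mp\ii)\omega$ is
\[
\Theta=\nu+\big|\,|\Im h|+\epsilon^{-1}\Re h\,\big|.
\]
Considering the cases $\Re h\ge0$ and $\Re h<0$ separately gives $\|\omega\|_*+|h|\le2\Theta$. The second summand of the velocity changes the derivative of $\nu$ by at most $6\delta\epsilon^{-1}(\|\omega\|_*+|h|)\le\Theta$. Hence $\nu$ has derivative at least $3\Theta-\Theta\ge2\nu$ in this direction.

Now put $F=\log\max(\nu,0)-y$, and let $\eta>0$ be small. By \eqref{E:crude}, $F_\eta\le C-y/2$ on semistable pairs. So by Lemma~\ref{L:max}, some $F_\eta(\,\cdot\,,v)$ has a local maximum on the closed half-plane $y\ge Y$, at a semistable pair with $\nu>0$. The direction found above points into this half-plane, and $F_\eta$ has derivative at least $1-2\eta|g|>0$ along it. This is a contradiction.
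\end{proof}

\section{The nilpotent orbit theorem}\label{S:main}

\subsection{The quotient by massless objects}
By Proposition~\ref{P:cone}, for large $y$ we have $\Re h\ge0$ on semistable pairs, with equality only when $v\in\Lambda'$. So Lemma~\ref{L:constant} applies. For $y\ge Y$ with $Y$ large, the category $\cK$ of objects whose HN factors have classes in $\Lambda'$ is independent of $z$ and closed under taking stable factors. It is preserved by $\Phi$, and its classes span $\Lambda'_\bQ$ by Proposition~\ref{P:lattice}.

On semistable objects of $\cK$ we have $h=0$. So \eqref{E:limits} gives $\Im g\ge\pi$ on them, after enlarging $Y$. By Lemma~\ref{L:variation}, for $0\ne L\in\cK$ and $y\ge Y$,
\begin{equation}\label{E:rotate}
\phi^\pm_{x+\ii y}(L)-x\ \text{ is non-decreasing in }x,\qquad m_{\ii y}(L)=O(e^{-\pi y}).
\end{equation}
By \eqref{E:gap}, objects outside $\cK$ have mass at least $c$. Thus $\cK$ is the category of massless objects, and $\Lambda'=\Lambda_{>0}$.

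\begin{thm}\label{T:orbit}
The category $\cK$ is thick. For $y\gg0$ there is a holomorphic family $\sigma^0_z=(Z^0_z,\cP^0_z)$ of stability conditions on $\cD/\cK$ with lattice $\Lambda/\Lambda'$. Its masses satisfy
\[
\|e^{zN}\bar v(E)\|\le Cm^0_z(\bar E),\qquad m^0_z(\bar E)\le4m_z(E).
\]
The image of $\cP_z(\phi)$ lies in $\cP^0_z[\phi-\epsilon(y),\phi+\epsilon(y)]$, where $\epsilon(y)\to0$.
\end{thm}
\begin{proof}
Let $0<\theta\le\pi/10$. Fix $z$ with $y$ so large that all semistable classes have $|h|\le2$, and either $h=0$ or $|\arg h|\le\theta/2$. Consider the central charges $Z_z+\tau Z_z^0$. Their zeros $\tau=-1/h$ avoid the three half-planes
\[
\Re\tau>-\tfrac14,\qquad\Im(e^{\ii\theta}\tau)>-\eta,\qquad\Im(e^{-\ii\theta}\tau)<\eta
\]
for small $\eta>0$. By Lemma~\ref{L:pencil}, $\sigma_z$ extends to a pencil over each, and these agree for real $\tau\ge0$.

For real $\tau>0$, we claim that the slicing is within $\theta/\pi$ of $\cP_z$. Put $w=-e^{-\ii\theta}/\tau$. Multiplying by $w$ gives a pencil over $w\in\bH$, with phases $\phi^\pm_\tau+\frac1\pi\arg w$. For real $\tau>0$ we have $\arg w=\pi-\theta$. As $\Re w\to-\infty$ with $\Im w$ fixed, we have $\tau\to0$ and $\arg w\to\pi$. Corollary~\ref{C:pencil}(2) thus gives $\phi_\tau^\pm\le\phi_z^\pm+\theta/\pi$. The coordinate $w=e^{\ii\theta}/\tau$ gives the lower bound in the same way.

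Let $E$ be semistable for a real $\tau\ge0$, with $\sigma_z$-HN factors $E_j$. By the claim, the $Z_z^0(E_j)$ lie in a sector of angle $3\theta$. Proposition~\ref{P:cone} and Lemma~\ref{L:pencil} give
\[
\|e^{zN}\bar v(E)\|\le C\sum_j|Z^0_z(E_j)|\le2C|Z^0_z(E)|\le\frac{2C}{\tau+1/4}\,|(Z_z+\tau Z^0_z)(E)|.
\]
So Proposition~\ref{P:end} applies with $w=\ii(\tau+\frac14)$ and $A=-\ii Z^0_z$. It shows that $\cK$ is thick and produces $\sigma^0_z$. Taking $\theta=\pi/10$ gives the first mass bound, uniformly in $z$. The second is Corollary~\ref{C:pencil}(1). The construction does not depend on $\theta$, which may tend to zero as $y\to\infty$. So the claim gives the assertion on slicings.

Finally, let $z'$ be near $z$. By the claim, $\cP^0_z$ and $\cP^0_{z'}$ are at distance less than $\frac12$. By (S3), $\sigma^0_{z'}$ is the small deformation of $\sigma^0_z$ with central charge $Z^0_{z'}$. So the family is holomorphic.
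\end{proof}

We write $\phi^{0,\pm}_z$ for the extreme phases of $\sigma^0_z$, and we enlarge $Y$ so that $\epsilon(y)<\frac12$ for $y\ge Y$.

\begin{lem}\label{L:heavy}
Every $\sigma_z$-HN factor of $E$ outside $\cK$ has phase between $\phi^{0,-}_z(\bar E)-\epsilon(y)$ and $\phi_z^{0,+}(\bar E)+\epsilon(y)$.
\end{lem}
\begin{proof}
Let $F$ be such a factor of greatest phase $\phi$. Discarding the factors above it does not change $\bar E$. So we may assume there is a triangle $F\to E\to G$ with $G\in\cP_z(<\phi)$. The object $\bar F\ne0$ has phases at least $\phi-\epsilon(y)$, while $\bar G[-1]$ has phases at most $\phi-1+\epsilon(y)$. So $\bar F$ is not a summand of $\bar G[-1]$, and $\bar F\to\bar E$ is non-zero. This gives the upper bound, and the lower bound is dual.
\end{proof}

\subsection{Existence of the limit}

\begin{thm}\label{T:limit}
For every degeneration and every $x$, the path $\sigma_{x+\ii y}$ has a limit slicing and is quasi-convergent. Its slicings for $y\ge1$ lie at bounded distance from one another.
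\end{thm}
\begin{proof}
By translation and Theorem~\ref{T:monodromy}, we may assume that $x=0$ and \eqref{E:expansion} holds. We argue by induction on the rank of $\Lambda$. On a half-plane $y>Y$, the family restricts to a degeneration on $\cK$, unless $\cK=0$. Its lattice has smaller rank because $a_0\ne0$. So on $\cK$ the path has a limit slicing, and its slicings for $y\ge Y$ are within some distance $C_1$ of one another. By Theorems~\ref{T:orbit} and \ref{T:poly}, the path $\sigma^0_{\ii y}$ has a limit slicing $\cQ$ on $\cD/\cK$. By Corollary~\ref{C:poly}, every $\cP^0_z$ is within $d$ of $\cQ$, where $N^{d+1}=0$.

We check condition (2) of Proposition~\ref{P:devissage} by winding around the puncture. Let $E\notin\cK$ and $\beta=\phi^+_\cQ(\bar E)$. Put $z_0=n+\ii Y$ with $n\ge C_1+d+1$. Truncating $E$ with respect to $\sigma_{z_0}$ gives $L'\to E\to E'$ with $\phi^+_{z_0}(E')\le\beta+d+1$, and $L'\in\cK$ by Lemma~\ref{L:heavy}.

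Let $y\ge Y$, and let $L\in\cK$ be $\sigma_{\ii y}$-semistable of phase greater than $\beta$. By \eqref{E:rotate},
\[
\phi^-_{z_0}(L)>\beta-C_1+n\ge\beta+d+1,
\]
so $\Hom(L,E')=0$. The first $\sigma_{\ii y}$-HN factor of $E'$ therefore lies outside $\cK$ or has phase at most $\beta$. Lemma~\ref{L:heavy} gives $\limsup\phi^+_{\ii y}(E')\le\beta$. The dual argument at $-n+\ii Y$ produces $E''$. Hence the path has a limit slicing, and it is quasi-convergent by Theorem~\ref{T:HJR} and \eqref{E:expansion}.

For the last assertion, let $y,y'\ge Y$, and let $F$ be the first $\sigma_{\ii y'}$-HN factor of an object $E$. If $F\in\cK$, the non-zero map $F\to E$ gives $\phi^+_{\ii y'}(E)\le\phi^+_{\ii y}(E)+C_1$. Otherwise,
\[
\phi^+_{\ii y'}(E)\le\phi^{0,+}_{\ii y'}(\bar E)+1\le\phi^{0,+}_{\ii y}(\bar E)+d+1\le\phi^+_{\ii y}(E)+d+2 .
\]
The argument for $\phi^-$ is dual.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:B}]
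For large $y$, the mass of $E$ is the sum of the masses of its limit HN factors $G_j$, and $m_{\ii y}(G_j)\sim|Z_{\ii y}(G_j)|$. The functions $Z_{\ii y}(v)$ span a finite-dimensional space, so finitely many growth rates occur. With Theorem~\ref{T:HJR} this proves (1) and gives pre-stability conditions on the $\cG_{\alpha,k}$.

For the assertions about $\cG_{\alpha,k}$ it suffices to treat $\alpha=0$. The other cases follow by induction from the degeneration on $\cK$, since dividing by $q^\alpha$ replaces $\Phi$ by $\Phi[-2\alpha]$. By Corollary~\ref{C:poly} and Theorem~\ref{T:orbit}, we have $y^j\|N^je^{\ii yN}\bar v(E)\|\le Cm_{\ii y}(E)$ for all $j$ and large $y$. Let $E\in\cD_{0,k}$. Taking $j$ maximal with $N^j\bar v(E)\neq0$ shows that $j\le k$. Hence
\begin{equation}\label{E:final}
N^{k+1}\bar v(E)=0,\qquad\|N^k\bar v(E)\|\le C\lim_{y\to\infty}y^{-k}m_{\ii y}(E).
\end{equation}
So $N^k\bar v$ descends to $\cG_{0,k}$, the support property holds, and $y^{-k}Z_{\ii y}(E)\to\frac{\ii^k}{k!}a_0(N^k\bar v(E))$. This is (2).

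By Proposition~\ref{P:schwarz}, $m_{\ii y}(\Phi E)=m_{1+\ii y}(E)$ is comparable to $m_{\ii y}(E)$. So $\Phi$ preserves the filtration, and it preserves the central charge on $\cG_{0,k}$ by \eqref{E:final}. Let $E\in\cP_\infty(\phi)$ lie outside $\cK$. Theorem~\ref{T:orbit} and Corollary~\ref{C:poly} give $\phi^{0,\pm}_{1+\ii y}(\bar E)\to\phi$. By Lemma~\ref{L:heavy}, every limit HN factor of $\Phi E$ outside $\cK$ has phase $\phi$. So $\Phi$ preserves the slicing of $\cG_{0,k}$.

Finally, $\Re g\to0$ uniformly by \eqref{E:limits}. Hence $\limsup_n\frac1n|\log m_{\ii y}(\Phi^nE)|$ tends to zero as $y\to\infty$. By (S2) this quantity is the same at all points of $\bH$, so it vanishes.
\end{proof}

\begin{cor}\label{C:vanishing}
If $a_0\circ N^{k+1}=0$, then the image of $N^{k+1}$ lies in the rational span of the classes of massless objects.
\end{cor}
\begin{proof}
Every $Z_{\ii y}(v)$ is $O(y^k)$, so $\cD=\cD_{0,k}$. Apply \eqref{E:final}.
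\end{proof}

\section{K3 and abelian surfaces}\label{S:K3}

Let $S$ be a complex projective K3 surface. Let $\Lambda$ be its numerical Grothendieck group, and identify $\Hom(\Lambda,\bC)$ with $\Lambda_\bC$ by the Mukai pairing. In the domain $\{[Z]:(Z,Z)=0,\ (Z,\bar Z)>0\}$, take the component containing $[e^{\ii\omega}]$ for ample $\omega$. Let $\Omega$ be the complement in it of the hyperplanes orthogonal to $(-2)$-classes. Let $\Gamma$ be the group of isometries of $\Lambda$ that preserve $\Omega$ and act trivially on the discriminant group. The quotient $\Gamma\backslash\Omega$ is the K\"ahler moduli space of $S$, which is the period space of its mirror family; see \cite{Ha}.

\begin{thm}\label{T:K3}
Let $\wp\colon\bH\to\Omega$ be holomorphic, with $\wp(z+1)=\gamma\wp(z)$ for some $\gamma\in\Gamma$. After a base change $z\mapsto nz$, there is a degeneration on $\cD^b(S)$ with $[Z_z]=\wp(z)$. If $\gamma$ has finite order, its limit is a point of $\Astab(S)$.
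\end{thm}
\begin{proof}
The map $\wp$ is the period map of a polarized integral variation of Hodge structure of weight two over the punctured disc. By the monodromy and nilpotent orbit theorems \cite[\S4]{Sch}, after base change $\gamma^{-1}=e^N$ is unipotent and $\wp$ is represented by $Z_z=a(q)\circ e^{zN}$, with $a$ holomorphic and nowhere zero on the disc.

By \cite[Thm.~1.1]{Br08}, the distinguished component $\Stab^\dagger(S)$ is a Galois cover of an open set containing the cone over $\Omega$, and its deck transformations are induced by autoequivalences. So $Z_z$ lifts to a family $\sigma_z$. The isometry $\gamma$ extends by the identity on the transcendental lattice to an orientation-preserving Hodge isometry. By \cite[Prop.~7.9]{Ha}, any such isometry is induced by an autoequivalence $\Psi$ preserving $\Stab^\dagger(S)$. The families $\Psi\sigma_z$ and $\sigma_{z+1}$ have the same central charges, so they differ by a deck transformation. This gives $\Phi$. If $\gamma$ has finite order then $N=0$, and the last assertion follows from Theorem~\ref{T:B}.
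\end{proof}

We end by showing that for $k>0$, the lattice in Theorem~\ref{T:B}(2) cannot be replaced by the full subquotient of $\Lambda$.

\begin{ex}\label{Ex:abelian}
Let $X$ be the square of a complex elliptic curve, with fiber classes $f_1,f_2$ and diagonal $\Delta$. Let $\Lambda$ be its numerical Grothendieck group. By \cite[\S15]{Br08}, the central charges
\[
Z_z=-\int_Xe^{-\ii f_1-zf_2}\,\mathrm{ch}(-),\qquad z\in\bH,
\]
underlie geometric stability conditions, and their stable objects have $v^2\ge0$. They form a degeneration with $\Phi=-\otimes\mathcal O(-f_2)$. Here $N$ is multiplication by $-f_2$, so $N\ne0=N^2$.

By Proposition~\ref{P:end}, $\cD_{0,0}$ is generated by stable objects with $Nv=0$. These have rank zero, $c_1\cdot f_2=0$ and $c_1^2\ge0$. So $c_1\in\bQ f_2$ by the Hodge index theorem.

Let $L=\mathcal O(\Delta-f_1)$, so that $c_1(L)\cdot f_2=0$ and $c_1(L)^2=-2$. Line bundles on an abelian variety are stable for every numerical stability condition \cite{FLZ}. Since $Z_{\ii y}(L^{\otimes n})/y\to1$, all the $L^{\otimes n}$ are semistable of mass one in $\cG_{0,1}$. Their classes are unbounded modulo those of $\cD_{0,0}$. So the limit fails the support property with respect to $\Lambda/v(\cD_{0,0})^{\mathrm{sat}}$, and it is not a point of $\Astab(X)$. It satisfies the support property with respect to $Nv$, by Theorem~\ref{T:B}.
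\end{ex}

\end{document}
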